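\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbb P}\newcommand{\bE}{\mathbb E}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\DeclareMathOperator{\Dim}{Dim}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Capa}{Cap}\DeclareMathOperator{\Circ}{Circ}
\DeclareMathOperator{\Arm}{Arm}\DeclareMathOperator{\area}{area}

\begin{document}
\title{Discrete uniformization and percolation\\ on planar triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that site percolation on a bounded degree triangulation of the plane has critical probability at most $1/2$ if the isoperimetric dimension is at least two, and that two cannot be replaced by any smaller number. This decides the three isoperimetric criteria conjectured by Benjamini and Schramm in 1996: the first is correct and the other two are false. We also construct triangulations of polynomial growth with arbitrarily small critical probability, which disproves a conjecture of Benjamini.

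\vskip.2cm
\noindent{\it Keywords:} Percolation, Uniformization, Square tiling, Isoperimetric dimension, Capacity.
\end{abstract}

\section{Introduction}

A classical theorem of Kesten states that site percolation on the triangular lattice has critical probability $1/2$ \cite{Kes}. The value $1/2$ comes from self-duality, and site percolation is self-dual on every triangulation of the plane. Some geometric assumption is still needed to identify the critical point, since a thin half-infinite tube has critical probability one. In this work we determine how much isoperimetry forces percolation above $1/2$.

By a \emph{triangulation} we mean the graph of a locally finite simplicial triangulation of the plane, or equivalently of an open disc. Under $\bP_p$ the vertices are colored independently, black with probability $p$ and white otherwise. The critical probability $p_c(G)$ is the infimum of those $p$ for which there is an infinite black cluster with positive probability.

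\begin{definition}
Let $\partial A$ denote the set of edges with exactly one endpoint in $A$. The \emph{isoperimetric dimension} of an infinite connected graph $G$ is
\[
\Dim(G)=\sup\Big\{d\ge1:\ \inf_A \frac{|\partial A|}{|A|^{(d-1)/d}}>0\Big\},
\]
where $A$ ranges over the finite nonempty sets of vertices.
\end{definition}

Benjamini and Schramm \cite[Conjecture 3]{BS1} conjectured that a bounded degree triangulation has $p_c\le1/2$ under each of three successively weaker assumptions:
\begin{enumerate}
\item[(1)] $\Dim(G)\ge2$;
\item[(2)] $\Dim(G)>1$;
\item[(3)] $|\partial A|\ge f(|A|)\log|A|$ for all finite $A$, where $f(n)\to\infty$.
\end{enumerate}
Benjamini \cite[Section 2.1]{Ben} repeated the conjecture under (2), and proposed the converse bound $p_c\ge1/2$ for triangulations of polynomial growth. We resolve these questions as follows.

\begin{theorem}\label{t:dim}
For $d\ge1$, the following are equivalent.
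\begin{itemize}
\item[(a)] Every bounded degree triangulation $G$ with $\Dim(G)\ge d$ satisfies $p_c(G)\le1/2$.
\item[(b)] $d\ge2$.
\end{itemize}
In particular, the conjecture holds under (1), and fails under (2) and (3).
\end{theorem}

\begin{theorem}\label{t:growth}
For every $q>0$ there are a triangulation $G$ with $p_c(G)\le q$ and constants $C,D$ such that every ball of radius $r\ge1$ in $G$ has at most $Cr^D$ vertices.
\end{theorem}

\begin{remark}\label{r:intro}
\begin{enumerate}
\item[(i)] The positive part of Theorem \ref{t:dim} is stable. Given $p>1/2$ and a bound on the degrees, there is $\alpha<2$ such that $\Dim(G)>\alpha$ implies $p_c(G)\le p$. This follows from a capacity estimate for finite planar graphs, Theorem \ref{t:main}.
\item[(ii)] Under assumption (2), $p_c$ can be arbitrarily close to one.
\item[(iii)] Benjamini and Schramm also conjectured that $p_c<1/2$ when the Cheeger constant is positive. We do not consider that assertion.
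\end{enumerate}
\end{remark}

We next describe earlier work. Kozma \cite{Koz} proved $p_c<1$ for planar graphs of polynomial growth with $\Dim>1$. Georgakopoulos and Panagiotis \cite{GP} obtained the bound $1/2$ for \emph{bond} percolation on triangulations under a weak isoperimetric assumption. For site percolation, Haslegrave and Panagiotis \cite{HP} proved $p_c\le2/3$ when all degrees are at least six. Peled \cite{Pel} used circle packing to bound $p_c$ by a universal constant close to one on transient bounded degree triangulations. In the other direction, Glazman, Harel and Zelesko \cite{GHZ} proved $p_c\ge1/2$ for invariantly amenable unimodular planar graphs. By Theorem \ref{t:growth}, their assumption cannot be replaced by a polynomial upper bound on the growth.

Our approach has a parallel in Murugan's work on random walks \cite{Mur}. There one passes to a discrete conformal embedding, in which Euclidean annuli satisfy scale invariant estimates. These are carried back to the graph by means of modulus and capacity, which do not depend on the embedding. In \cite{Mur} the transfer rests on quasisymmetry of the embedding, which an isoperimetric inequality does not provide. We therefore uniformize a subgraph, chosen to maximize the probability of a black circuit minus a multiple of the modulus. When black has density less than $1/2$, black paths rarely cross regions where all tiles of the embedding are small. Maximality then forces the small tiles to occupy very little area. This lowers the exponent of the energy from $2$ to some $\alpha<2$, and a bound on the $\alpha$-capacity is incompatible with $\Dim(G)>\alpha$.

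The paper is organized as follows. Section \ref{s:prelim} collects background on percolation, modulus and rectangle tilings. In Section \ref{s:circ} we bound circuit probabilities by the modulus, using the color switching argument of \cite{ADA,Smi}. In Section \ref{s:arm} we deduce arm estimates in the tiling. Section \ref{s:por} treats the extremal subgraphs, and Section \ref{s:main} contains the capacity estimate and the positive part of Theorem \ref{t:dim}. The counterexamples are in Section \ref{s:ex}, which does not depend on Sections \ref{s:circ}--\ref{s:main}.

\section{Preliminaries}\label{s:prelim}

\subsection{Percolation}
We use Harris' inequality and the following theorem of Talagrand \cite{Tal} (see also \cite[Chapter 4]{Gri}). There is an absolute constant $c>0$ such that every increasing event $A$ depending on finitely many vertices satisfies
\begin{equation}\label{e:tal}
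\frac{d}{dp}\bP_p(A)\ge c\,\bP_p(A)(1-\bP_p(A))\log\frac1{2\max_v\bP_p(v\text{ is pivotal for }A)} .
\end{equation}

A triangle has zero or two edges whose endpoints differ in color. An \emph{interface} is the path obtained by passing from triangle to triangle across such edges. The black endpoints of the edges it crosses form a connected set, and so do the white ones.

We use two standard forms of planar duality. In a triangulation, the neighbors of a finite connected set contain a cycle that surrounds it. In a triangulated closed disc with boundary vertices $a\ne a'$, a set of vertices that meets every path between the two closed boundary arcs from $a$ to $a'$ contains a path from $a$ to $a'$.

\subsection{Modulus and capacity}
A \emph{cylindrical graph} $H$ is a finite simple graph drawn without crossings in $(\bR/\bZ)\times\bR$. We regard the cylinder as a sphere with two punctures $\pm\infty$. A \emph{circuit} is a simple cycle that separates the punctures, and $\Circ(H)$ is the event that $H$ has a circuit all of whose vertices are black.

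An antisymmetric function $\theta$ on directed edges is \emph{admissible} if its sum along every closed walk equals the winding number of the walk. Given weights $w_e\in[1,2]$, put
\[
\Mod^w(H)=\min\Big\{\sum_{e}w_e\theta(e)^2:\ \theta\text{ admissible}\Big\},
\]
where the sum is over undirected edges. The minimizer is unique, and is a rational function of $w$. We write $\Mod(H)$ when $w\equiv1$, so that $\Mod\le\Mod^w$.

If $H$ has a circuit and $\alpha>1$, put
\[
\Capa_\alpha(H)=\inf_f\sum_e|f(e^+)-f(e^-)|^\alpha .
\]
Here $e^\pm$ are the faces on the two sides of $e$, and $f$ ranges over the functions on faces with values in $[0,1]$ that equal $0$ at $-\infty$ and $1$ at $+\infty$. A function on the faces of a subgraph $S$ induces one on the faces of $H$, with the same sum. Hence
\begin{equation}\label{e:mono}
\Capa_\alpha(H)\le\Capa_\alpha(S)\qquad\text{if $S\subset H$ has a circuit.}
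\end{equation}

\subsection{Rectangle tilings}\label{ss:tiling}
Our uniformization is the tiling of Brooks, Smith, Stone and Tutte \cite{BSST}. We use its cylindrical form \cite{BS2} (see \cite{BGS} for general weights), applied to the dual graph with conductances $1/w_e$ and poles $\pm\infty$.

\begin{theorem}\label{t:tiling}
Let $S$ be a nonempty cylindrical graph that is a union of circuits. Let $m=\Mod^w(S)$, and suppose that the minimizer $\theta$ vanishes on no edge. Then $(\bR/\bZ)\times[0,m]$ has a tiling by rectangles $R_e$, one for each edge, with the following properties.
\begin{enumerate}
\item[(a)] $R_e$ has width $|\theta(e)|$ and height $h(e)=w_e|\theta(e)|$.
\item[(b)] Each vertex $v$ corresponds to a vertical segment $I_v$, which is the union of one vertical side of each $R_e$, $e\ni v$. These segments have disjoint interiors. If $\theta(v,v')>0$, the left side of $R_{vv'}$ lies in $I_v$ and the right side in $I_{v'}$.
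\item[(c)] There is a function $y$ on the faces with values in $[0,m]$, equal to $0$ at $-\infty$ and to $m$ at $+\infty$, such that $|y(e^+)-y(e^-)|=h(e)$.
\end{enumerate}
\end{theorem}
The references treat connected graphs. In general, one stacks the tilings of the components.

We redraw $S$ using the tiling. Place $v$ at the midpoint of $I_v$. Draw $e=vv'$ along $I_v$, then along the horizontal midline of $R_e$, then along $I_{v'}$. Finally, move the portions that run along the segments by less than $\frac12\min_e h(e)$, so that the edges become disjoint. The new drawing has the same circuits.

Call the length $\ell(v)$ of $I_v$ the \emph{size} of $v$. Suppose that the degrees are at most $\Delta$, and write $B(z,t)$ for closed balls in the flat cylinder. Then
\begin{align}
\operatorname{diam}(vv')&\le3\max(\ell(v),\ell(v'))\quad\text{for each edge $vv'$},\label{e:diam}\\
\sum_{v\in B(z,t),\ \ell(v)\le t}\ell(v)^2&\le36\pi\Delta^2t^2 .\label{e:pack}
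\end{align}
To see \eqref{e:pack}, note that the tallest tile at $v$ has area at least $\ell(v)^2/(2\Delta^2)$ and lies in $B(v,2\ell(v))$. Each tile is used by at most two vertices.

\section{Circuit probabilities and modulus}\label{s:circ}

In this section the colors are fair. We prove that a black circuit is unlikely when the modulus is small.

Let $T$ be a simple triangulation of the sphere. The \emph{apex} of a directed edge is the third vertex of the triangle on its left. A \emph{black block} is a block of the subgraph induced by the black vertices, that is, a maximal $2$-connected subgraph or a bridge. A \emph{contour} is the boundary of a face of a black block, oriented with the face on its left, provided that this face is not a triangle of $T$. Thus a contour is a simple cycle, or a bridge traversed in both directions.

If a directed edge and its apex are black, then its left triangle is a face of a black block. It follows that a directed edge lies on a contour exactly when its endpoints are black and its apex is white. That contour is then unique.

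Let $N(e,e')$ be the probability that the directed edges $e,e'$ lie on a common contour. The next lemma is a version of color switching \cite{ADA,Smi}.

\begin{lemma}\label{l:switch}
Let $x\ne x'$ be triangles, with counterclockwise boundary edges $e_i=(v_i,v_{i+1})$ and $e'_j=(v'_j,v'_{j+1})$, where $i,j\in\bZ/3\bZ$. Then $N(e_i,e'_j)$ depends only on $i+j$.
\end{lemma}

\begin{proof}
Pair each vertex $v_k$ of $x$ with the vertex $\bar v_k=v'_{i+j+1-k}$ of $x'$. We claim that $e_i,e'_j$ lie on a common contour if and only if there are disjoint paths $P_k$ from $v_k$ to $\bar v_k$ with $P_i,P_{i+1}$ black and $P_{i+2}$ white. Paths of length zero are allowed.

If such paths exist, the black ones show that $e_i,e'_j$ lie in the same block. The white one shows that $x,x'$ lie in the same face of that block.

Conversely, deleting $e_i,e'_j$ from a common contour leaves the two black paths. Follow the interface that leaves $x$ through $v_{i+1}v_{i+2}$ until it returns through $v_{i+2}v_i$. It stays in the face bounded by the contour. Its black vertices form a walk from $v_{i+1}$ to $v_i$, each step of which is an edge of a visited triangle other than $x$. By maximality of the block, no black path through the face joins two distinct vertices of the contour. The walk must therefore pass from $P_{i+1}$ to $P_i$ along $e'_j$. So the interface visits $x'$, and its white vertices supply $P_{i+2}$. This proves the claim.

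The pairing depends only on $i+j$. It remains to show that the probability of three disjoint paths, two black and one white, does not depend on which path is white. Let $\{a,b,c\}=\bZ/3\bZ$. Let $A_\sigma$ be the event that there are disjoint paths with $P_a$ black, $P_b$ white and $P_c$ of color $\sigma$.

If $v_a$ is black and $v_b$ is white, follow the interface that leaves $x$ through $v_av_b$ until it enters $x$ or $x'$. Let $Z$ be the set of endpoints of the edges crossed. Let $\mathcal G$ be the event that this interface exists and ends by entering $x'$ through $\bar v_a\bar v_b$, with $\bar v_a$ black. We claim that
\[
A_\sigma=\mathcal G\cap\{\text{$v_c$ is joined to $\bar v_c$ by a path of color $\sigma$ that avoids $Z$}\}.
\]
The right side implies the left, since $Z$ contains suitable paths $P_a,P_b$. Suppose that $A_\sigma$ occurs. If $P_a,P_b$ are both trivial, then $Z=\{v_a,v_b\}$ and the conclusion is immediate. Otherwise they form a simple cycle together with $v_av_b$ and $\bar v_a\bar v_b$. The path $P_c$ lies on one side of this cycle, and hence so do $x$ and $x'$. The interface enters the other side, and can leave it only through $\bar v_a\bar v_b$. Thus $\mathcal G$ occurs and $Z\cap P_c=\emptyset$.

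Each event $\mathcal G\cap\{Z=Z_0\}$ is determined by the colors on $Z_0$. Reversing the colors off $Z$ therefore gives $\bP_{1/2}(A_{\rm black})=\bP_{1/2}(A_{\rm white})$. Reversing all colors in $A_{\rm white}$ gives the event that $P_a$ is white and the other two paths are black.
\end{proof}

Correlations of the current carried by self-avoiding loops were used by Cardy \cite{Car}. For contours, Lemma \ref{l:switch} gives an exact cancellation of these correlations.

\begin{lemma}\label{l:orth}
Let $\eta$ be a real function on the directed edges of $T$, not necessarily antisymmetric, whose counterclockwise sum around each triangle is zero. Then
\[
Q(\eta):=\bE_{1/2}\sum_{\text{contours }\gamma}\Big(\sum_{e\in\gamma}\eta(e)\Big)^2\le\frac38\sum_{e\text{ directed}}\eta(e)^2 .
\]
\end{lemma}

\begin{proof}
We have $Q(\eta)=\sum_{e,e'}N(e,e')\eta(e)\eta(e')$. For $k\in\bZ/3\bZ$, define $\eta_k$ by $\eta_k(e_i)=\eta(e_{i+k})$ on every triangle. Two distinct triangles contribute
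\[
\sum_{i,j}\eta(e_i)\eta(e'_j)\sum_kN(e_{i-k},e'_{j-k})
\]
to $\sum_kQ(\eta_k)$. By Lemma \ref{l:switch} the inner sum does not depend on $i,j$, so this contribution vanishes. Within one triangle, $N(e,e)=1/8$ and $N(e,e')=0$ for $e\neq e'$. Hence $\sum_kQ(\eta_k)=\frac38\sum\eta(e)^2$. Each $Q(\eta_k)$ is nonnegative.
\end{proof}

\begin{prop}\label{p:circ}
Every cylindrical graph satisfies $\bP_{1/2}(\Circ(H))\le5\Mod(H)$.
\end{prop}

\begin{proof}
Each circuit lies in one block of $H$, and the blocks share no edges. So we may assume that $H$ is $2$-connected and has a circuit. Its faces are then bounded by simple cycles. Fix an admissible $\theta$ and a large integer $n$. We extend $H$ to a simple triangulation $T$. In the face containing $\pm\infty$, put a vertex $o_\pm$ at the puncture and join it to all boundary vertices.

On the boundary of any other face, $\theta(v,v')=u(v')-u(v)$ for some function $u$. Attach a triangle to each boundary edge inside the face, and give its new vertex the average of the two values of $u$. Repeat on the new boundary, $n$ times in all. An original edge $e$ produces new edges whose squared increments sum to
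\[
\sum_{k=1}^n2^k\big(2^{-k}\theta(e)\big)^2\le\theta(e)^2 .
\]

What remains is a polygon $(x_i)$ with $O(2^n)$ vertices and increments $O(2^{-n})$. Insert a parallel polygon $(x'_i)$ with $u(x'_i)=u(x_i)$, and join $x'_i$ to $x_i$ and $x_{i+1}$. Triangulate the inner polygon by repeatedly cutting off a vertex at which $u$ is largest. This operation never increases the largest increment. The squared increments added in this paragraph therefore sum to $O(2^{-n})$. The increments of $u$ extend $\theta$ to an admissible function on $T\setminus\{o_\pm\}$.

On the counterclockwise edges of triangles not containing $o_\pm$, let $\eta=\theta$. On a triangle with apex $o_-$ and base $e$, let $\eta(e)=\theta(e)$, and let $\eta=-\theta(e)/2$ on the other two edges. On the triangles containing $o_+$, let $\eta=0$. Each side of an edge $e$ of $H$ accounts for at most $3\theta(e)^2$, so
\[
\sum\eta^2\le6\sum_{e\in H}\theta(e)^2+O(2^{-n}).
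\]

Suppose that $o_-$ is white and that $H$ has a black circuit. Consider the black block containing this circuit, and its face containing $o_-$. That face lies on the same side of the circuit as $o_-$. Its boundary is thus a contour that separates $o_-$ from $o_+$, and $\eta=\theta$ along it. The sum of $\eta$ over this contour is $\pm1$. Lemma \ref{l:orth} gives $\frac12\bP_{1/2}(\Circ(H))\le\frac38\sum\eta^2$, and we let $n\to\infty$.
\end{proof}

\begin{cor}\label{c:cross}
Let $a,a'$ be nonadjacent vertices of a finite simple graph $H$, and suppose that $H$ is planar after adding the edge $aa'$. If $u(a)=0$ and $u(a')=1$, then
\[
\bP_{1/2}(\text{a black path joins $a$ to $a'$})\le5\sum_{vv'\in H}|u(v)-u(v')|^2 .
\]
\end{cor}

\begin{proof}
Add the edge $aa'$, with the punctures on its two sides. The increments of $u$, extended by zero on $aa'$, are admissible for one orientation of the cylinder.
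\end{proof}

\section{Arm estimates in the tiling}\label{s:arm}

We now obtain scale invariant estimates in the uniformized picture. Let $S$ be drawn as in Section \ref{ss:tiling}, with degrees at most $\Delta$. Call an edge \emph{$s$-small} if both endpoints have size at most $s$.

For $r<R\le1/4$, let $\Arm(z,r,R;s)$ be the event that the circles of radii $r$ and $R$ about $z$ are joined by a curve running along $s$-small edges with black endpoints. By \eqref{e:diam}, this event depends only on the vertices whose distance from $z$ lies in $[r-3s,R+3s]$.

\begin{lemma}\label{l:rsw}
There are $k=k(\Delta)\ge16$ and $c_0=c_0(\Delta)>0$ such that
\[
\bP_{1/2}(\Arm(z,r,3r;s))\le1-c_0\qquad\text{whenever }2ks\le r\le1/12 .
\]
\end{lemma}

\begin{proof}
Take $z=0$. Stop a crossing curve when it first reaches the boundary of $[-2r,2r]^2$. Suppose that it does so on the top side; the other sides are treated in the same way. Keep the part of the curve after its last visit to $[-2r,2r]\times\{r\}$. Divide this segment into $k$ equal intervals, and let $J$ be one that contains the starting point. Let $x$ be the midpoint of $J$, and $\Omega$ the open upper half-disc of radius $r$ about $x$. The curve joins $J$ to the circular arc of $\partial\Omega$ inside $\Omega$. We show that, for a fixed $J$ and large $k$, this has probability at most $1/2$. Harris' inequality then gives the lemma with $c_0=2^{-4k}$.

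Restrict the drawing of the $s$-small edges to $\Omega$. Contract $J$ to a vertex $a$ and the circular arc to a vertex $a'$. Discard loops, repeated edges, and pieces of edges that end elsewhere on $\partial\Omega$. Corollary \ref{c:cross} applies to the resulting graph.

Let $r_1=4r/k$. Let $\psi(t)$ equal $0$ for $t\le r_1$, equal $1$ for $t\ge r/2$, and be affine in $\log t$ in between. Set $u(v)=\psi(|v-x|)$, $u(a)=0$ and $u(a')=1$. Since $3s\le r_1/2$, the edges at $a$ and $a'$ have zero increment. For any other edge $vv'$ with $\ell(v)\ge\ell(v')$, \eqref{e:diam} gives
\[
|u(v)-u(v')|\le\frac{6\,\ell(v)}{\max(|v-x|,r_1)\log(k/8)} .
\]
We sum over dyadic annuli about $x$ and use \eqref{e:pack}. The sum of the squared increments is then at most $C\Delta^3/\log k$. The vertices $a,a'$ are both black with probability $1/4$, so the probability in question is at most $20C\Delta^3/\log k$.
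\end{proof}

Below $1/2$, arms made of small edges decay faster than any power. Peled \cite{Pel} proved an estimate of this kind for packings when the density is sufficiently close to zero.

\begin{prop}\label{p:arm}
Let $q<1/2$. There is $K_0=K_0(\Delta,q)$ such that
\[
\bP_q(\Arm(z,4s,Ks;s))\le K^{-30}\qquad\text{whenever $K\ge K_0$ and $Ks\le1/4$.}
\]
\end{prop}

\begin{proof}
Consider $A=\Arm(z,r,3r;s)$ with $r\ge Ls$, where $L$ is large. Suppose that $v$ is pivotal. When $v$ is made black, there is a crossing curve that uses an edge at $v$. This curve has diameter at least $2r$. Hence $\Arm(v,t,3t;s)$ occurs for all $t=4^i\cdot2ks$ with $i\geq0$ and $3t\le r$. These events are independent and do not involve the color of $v$.

By Lemma \ref{l:rsw}, $\bP_p(v\text{ is pivotal})$ thus tends to zero as $L\to\infty$, uniformly in $S,z,r,v$ and $p\le1/2$. We also have $\bP_{1/2}(A)\le1-c_0$. Divide \eqref{e:tal} by $\bP_p(A)(1-\bP_p(A))$ and integrate over $[q,1/2]$. This yields $L=L(\Delta,q)\ge2k$ for which $\bP_q(A)\le4^{-60}$.

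The event $\Arm(z,4s,Ks;s)$ implies the independent events $\Arm(z,t,3t;s)$ for $t=4^iLs$ with $i\ge0$ and $3t\le Ks$. If $K\ge9L^2$, there are at least $\frac12\log_4K$ of them.
\end{proof}

\section{Porosity of extremal tilings}\label{s:por}

The aim of this section is to find subgraphs whose tilings have little area in small tiles. Fix $q<1/2$ and a cylindrical graph $H$ with degrees at most $\Delta$, where $\Delta\ge2$.

We first remove degenerate tiles by a choice of weights. Suppose that $e$ lies on a circuit of a subgraph $S$. The value at $e$ of the minimizer for $\Mod^w(S)$ is a rational function of $w$, defined for all positive weights. It is not identically zero: if the weights equal $1$ on the circuit and tend to $0$ elsewhere, its absolute value tends to the reciprocal of the length of the circuit. We fix $w$, with values in $[1,2]$, at which none of these finitely many rational functions vanishes.

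\begin{definition}
For $\lambda>0$, let
\[
\phi(\lambda)=\max_{S\subset H}\big[\bP_q(\Circ(S))-\lambda\Mod^w(S)\big].
\]
A subgraph is \emph{$\lambda$-extremal} if it attains this maximum and is minimal under inclusion among the subgraphs that do.
\end{definition}

By minimality, an extremal subgraph is a union of circuits. If it is nonempty, Theorem \ref{t:tiling} applies to it.

\begin{prop}\label{p:por}
There are $\alpha\in(3/2,2)$ and $C$, depending only on $\Delta$ and $q$, with the following property. If $0<\lambda\le8$, and $S$ is a nonempty $\lambda$-extremal subgraph with $\Mod^w(S)=m$, then its tiling satisfies
\[
\sum_{e\in S}h(e)^\alpha\le C\lceil m\rceil\lambda^{-1/3}.
\]
\end{prop}

\begin{proof}
Let $E$ be a set of edges of $S$. The minimizer for $S$ remains admissible on $S\setminus E$, so $\Mod^w(S\setminus E)\le m-\sum_{e\in E}\area(R_e)$. By extremality,
\begin{equation}\label{e:ext}
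\lambda\sum_{e\in E}\area(R_e)\le\bP_q(\text{some black circuit of $S$ uses an edge of $E$}).
\end{equation}
We combine this with a counting argument familiar from the theory of mean porous sets \cite{KR}.

Fix an integer $K\ge K_0$, and put $M=K^2$ and $K'=4\Delta(K+6)$. We take $K$ so large that $4K'/M\le1/64$. Divide $(\bR/\bZ)\times[0,\lceil m\rceil]$ into $M$-adic squares, those of level $i\geq0$ having side $M^{-i}$.

Fix $n\ge1$, and let $U_n$ be the union of the tiles of height at most $M^{-n}$. For a square $Q$ of level $n$, let $Q_0\supset\dots\supset Q_n=Q$ be its ancestors. Call an index $i\in\{0,\dots,n-1\}$
\begin{itemize}
\item \emph{porous} for $Q$, if some child of $Q_i$ meets $U_n$ in a set of zero area;
\item \emph{peripheral} for $Q$, if $Q_{i+1}$ is at distance less than $K'M^{-i-1}$ from the sides of $Q_i$;
\item \emph{fine} for $Q$, if it is neither porous nor peripheral.
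\end{itemize}
Every $Q$ has at least $n/3$ indices of one of these kinds. We treat the three cases in turn.

\smallskip\noindent\emph{Porous indices.}
Choose $Q$ uniformly at random, and let $J_i$ be the number of its porous indices below $i$. Then
\[
\mathbf 1\{\area(Q_i\cap U_n)>0\}\,(1-M^{-2})^{-J_i}
\]
is a supermartingale in $i$. So the part of $U_n$ in squares with at least $n/3$ porous indices has area at most $\lceil m\rceil\beta^n$, where $\beta=(1-M^{-2})^{1/3}\in(1/2,1)$.

\smallskip\noindent\emph{Peripheral indices.}
For uniform $Q$, the indices are peripheral independently, each with probability at most $4K'/M\le1/64$. The squares with at least $n/3$ such indices have total area at most $\lceil m\rceil2^n64^{-n/3}\le\lceil m\rceil\beta^n$.

\smallskip\noindent\emph{Fine indices.}
Let $z$ be the center of $Q$, and let $i$ be fine. Put $\sigma=M^{-i-1}$ and $s=s_i=4\Delta\sigma$. We claim that every edge meeting $B(z,Ks)$ is $s$-small.

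First, each tile that meets $B(z,(K+5)s)$ has height at most $4\sigma$. Otherwise both of its side lengths exceed $2\sigma$, and it contains a square of level $i+1$ lying in $B(z,(K+6)s)$. As $i$ is not peripheral, this square is a child of $Q_i$. As $4\sigma>M^{-n}$, it meets $U_n$ in a set of zero area. Then $i$ is porous, a contradiction.

Second, each segment $I_v$ that meets $B(z,(K+3)s)$ has length at most $s$. Otherwise a piece of it longer than $s$ lies in $B(z,(K+5)s)$. This piece is covered by the sides of at most $\Delta$ tiles of height at most $4\sigma$, which is impossible.

So all tiles and segments that meet $B(z,(K+3)s)$ have diameter at most $s$. If the edge $e=vv'$ meets $B(z,Ks)$, then one member of the chain $I_v,R_e,I_{v'}$ meets $B(z,(K+1)s)$. Moving along the chain, we find that all three meet $B(z,(K+3)s)$. This proves the claim.

Suppose that a black circuit uses an edge $e$ such that $h(e)\le M^{-n}$ and $R_e$ meets $Q$. The circuit passes within $2M^{-n}$ of $z$. It also reaches distance $1/2$ from $z$, since it winds around the cylinder. As $Ks_i\le1/4$, the claim shows that $\Arm(z,4s_i,Ks_i;s_i)$ occurs for every fine $i$. These events are independent, because $(K+3)s_{i+1}<s_i$. If $Q$ has at least $n/3$ fine indices, Proposition \ref{p:arm} bounds their joint probability by $K^{-10n}=M^{-5n}$.

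Let $E$ be the set of edges with $h(e)\le M^{-n}$ whose tile meets a square with at least $n/3$ fine indices. There are $\lceil m\rceil M^{2n}$ squares of level $n$, and the total area of all tiles is $m$. Hence \eqref{e:ext} gives
\[
\sum_{e\in E}\area(R_e)\le\lceil m\rceil\min(1,\lambda^{-1}M^{-3n})\le\lceil m\rceil\lambda^{-1/3}M^{-n}.
\]

\smallskip
Adding the three estimates and using $\lambda\le8$, we obtain
\[
\area(U_n)\le5\lceil m\rceil\lambda^{-1/3}\beta^n .
\]
This also holds for $n=0$, if $U_0$ denotes the union of all tiles. Since $h(e)^2\le2\area(R_e)$,
\[
\sum_eh(e)^\alpha\le2\sum_{n\ge0}M^{(n+1)(2-\alpha)}\area(U_n).
\]
It suffices to choose $\alpha\in(3/2,2)$ with $M^{2-\alpha}\beta<1$.
\end{proof}

\section{Percolation bounds using capacity}\label{s:main}

We can now prove the main estimate. Its statement does not refer to a tiling.

\begin{theorem}\label{t:main}
For every $\Delta$ and every $q<1/2$ there is $\alpha\in(1,2)$ with the following property. For each $\delta>0$ there is $C$ such that every cylindrical graph $H$ with degrees at most $\Delta$ satisfies
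\[
\bP_q(\Circ(H))\ge\delta\quad\Longrightarrow\quad\Capa_\alpha(H)\le C .
\]
\end{theorem}

\begin{proof}
Take $\alpha$ from Proposition \ref{p:por}, and write $\kappa=\Capa_\alpha(H)>0$. Let $\lambda_j=8\cdot2^{-j}$, let $S_j$ be $\lambda_j$-extremal, and let $m_j=\Mod^w(S_j)$.

Proposition \ref{p:circ} gives $\phi(8)=0$, while $\phi(\lambda)\to\bP_q(\Circ(H))$ as $\lambda\to0$. Using $S_j$ as a competitor for $\phi(\lambda_{j-1})$, we find $\phi(\lambda_j)-\phi(\lambda_{j-1})\le\lambda_jm_j$. Therefore
\begin{equation}\label{e:sum}
\delta\le\sum_{j\ge1}\lambda_jm_j .
\end{equation}

The terms with $m_j\le\delta/16$ contribute at most $\delta/2$. For any other $j$, apply \eqref{e:mono} with the function $y/m_j$ from Theorem \ref{t:tiling}(c). By Proposition \ref{p:por},
\[
\kappa\le m_j^{-\alpha}\sum_{e\in S_j}h(e)^\alpha\le C_1m_j^{1-\alpha}\lambda_j^{-1/3},
\]
where $C_1=C_1(\Delta,q,\delta)$. Solving for $m_j$ and substituting in \eqref{e:sum}, we obtain
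\[
\frac\delta2\le\Big(\frac{C_1}{\kappa}\Big)^{1/(\alpha-1)}\sum_{j\ge1}\lambda_j^{\,1-1/(3(\alpha-1))}.
\]
The series converges because $\alpha>3/2$. This bounds $\kappa$.
\end{proof}

\begin{proof}[Proof of (b) $\Rightarrow$ (a) in Theorem \ref{t:dim}]
Let $G$ have degrees at most $\Delta$, let $q<1/2$, and take $\alpha<2$ from Theorem \ref{t:main}. We show that $\Dim(G)>\alpha$ implies $p_c(G)\le1-q$. This proves the implication, and also Remark \ref{r:intro}(i).

Choose $d_0\in(\alpha,\Dim(G))$. By the co-area formula, $\|g\|_{d_0/(d_0-1)}\le C\|\nabla g\|_1$ for every finitely supported $g\ge0$. Applying this to $g^{\alpha(d_0-1)/(d_0-\alpha)}$ and using H\"older's inequality, we get the usual Sobolev inequality
\begin{equation}\label{e:sob}
\|g\|_{\alpha d_0/(d_0-\alpha)}\le C\|\nabla g\|_\alpha .
\end{equation}

Suppose that $\bP_q$-almost surely all white clusters are finite. Let $A$ be a finite connected set of vertices. The union of $A$ with the white clusters that meet it or are adjacent to it is finite and connected, and all its neighbors are black. So almost surely a black cycle surrounds $A$. Puncture the plane at a vertex of $A$. Then some finite subgraph $H$ of $G\setminus A$, viewed as a cylindrical graph, satisfies $\bP_q(\Circ(H))\ge1/2$.

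Theorem \ref{t:main} provides a function $f$ on the faces of $H$, and hence on the triangles of $G$, with $\sum_e|f(e^+)-f(e^-)|^\alpha\le C$. It equals $1$ on all triangles touching $A$, and vanishes on all but finitely many triangles. Let $g(v)$ be its value on any one triangle at $v$. For an edge $vv'$, the difference $|g(v)-g(v')|$ is at most the sum of the jumps of $f$ across the edges at $v$ and $v'$. Thus $\|\nabla g\|_\alpha$ is bounded independently of $A$. Since $g=1$ on $A$, this contradicts \eqref{e:sob} when $A$ is large.
\end{proof}

\section{Examples}\label{s:ex}

Both constructions start from a planar graph obtained by repeated substitution of edges, in the manner of the hierarchical lattices of \cite{BO}. Parallel copies keep the connection probabilities large at every scale. We then fill the faces without creating shortcuts.

For $\ell\ge3$, the \emph{cap} of perimeter $\ell$ is the following triangulated disc. Take the square grid $(\bZ/\ell\bZ)\times\{0,\dots,\ell\}$, add a diagonal in each square, and close the top cycle with the zigzag $1,-1,2,-2,\dots$. The bottom cycle is the \emph{rim}. To \emph{cap} a face is to identify its boundary cycle with a rim.

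\begin{lemma}\label{l:cap}
\begin{enumerate}
\item[(a)] Balls of radius $r\geq1$ in a cap have $O(r^2)$ vertices, uniformly in $\ell$. The distance in the cap between two rim vertices equals their distance along the rim.
\item[(b)] Let $A$ consist of at most half of the vertices of a cap, and suppose that $k$ edges of the cap lie in $\partial A$. Then $|A|\le4k^2$, and $A$ has at most $2k$ vertices on the rim.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The height, and the distance of the first coordinate from $0$, each change by at most one along an edge. This gives the volume bound. A path between rim vertices either reaches the top, and has length at least $2\ell$, or projects to the rim.

(b) Both bounds are trivial if $k\ge\ell/2$. Otherwise, call a row or column \emph{mixed} if it meets both $A$ and its complement. At most $k$ rows and $k$ columns are mixed. The unmixed rows and columns form a connected set that contains more than half of the vertices. They therefore avoid $A$. So each vertex of $A$ lies in a mixed row and a mixed column.
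\end{proof}

A graph with two terminals is said to be \emph{crossed} if its terminals are joined by a path whose interior vertices are black.

\subsection{Isoperimetric dimension below two}

\begin{example}\label{x:dim}
Fix integers $L\ge4$ and $b\ge2$. Let $\Lambda$ be the $L\times L$ rhombus in the triangular lattice. The \emph{pattern} is the plane graph formed by $b$ disjoint copies of $\Lambda$, one above another, and two terminals. The left terminal is joined to the whole first column of each copy, and the right terminal to the whole last column. The edges of the copies of $\Lambda$ are called \emph{inner edges}. Each copy has at most $3L^2$ of them.

Let $G_0$ be a single edge. To form $G_{n+1}$, replace each inner edge of the pattern by a copy of $G_n$, and cap the faces that come from the bounded faces of the pattern. For $n\ge1$, $G_n$ is a triangulated disc whose boundary consists of two paths between the terminals, called its \emph{sides}. The degrees are bounded independently of $n$. Indeed, the edges at the terminals are not replaced, and a nonterminal boundary vertex receives only one further cap.

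Fix a copy $\Lambda_*$ of $\Lambda$ in the pattern, and an edge $e_*$ joining two interior vertices of $\Lambda_*$. Identify $G_n$ with the copy that replaces $e_*$ in $G_{n+1}$. Each $G_n$ lies in the interior of the next, so $G=\bigcup_nG_n$ is a bounded degree triangulation of the plane.
\end{example}

The sides of $G_n$ have length $\ell_n$, where $\ell_0=1$ and $\ell_{n+1}=(L-1)\ell_n+2$. Thus $\ell_n\asymp(L-1)^n$. By Lemma \ref{l:cap}(a) and induction, $\ell_n$ is also the distance between the terminals of $G_n$. The number of vertices satisfies $|G_{n+1}|\le3bL^2|G_n|+C\ell_n^2$, and so
\begin{equation}\label{e:vol}
|G_{n+1}|\le C\ell_n^D,\qquad\text{where }D=\frac{\log(3bL^2)}{\log(L-1)}>2 .
\end{equation}
Here and in the next proof, the constants depend only on $L$ and $b$.

\begin{prop}\label{p:iso}
In Example \ref{x:dim}, $|A|\le C|\partial A|^D$ for all finite $A$. Hence $\Dim(G)\ge D/(D-1)$.
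\end{prop}

\begin{proof}
Call the copies of $G_n$ that occur in the construction \emph{$n$-cells}. Any two cells are nested or share no edge. A cell \emph{owns} the caps added in the last step of its construction. Each side of a cell lies on the rim of a single cap, which is owned by a strictly larger cell containing it.

Call a cap \emph{full} if more than half of its vertices are in $A$, and a cell \emph{full} if it owns a full cap. There are finitely many full cells. Let $X_1,\dots,X_J$ be the maximal ones, where $X_j$ is an $(n_j+1)$-cell. Every vertex of $A$ lies in some $X_j$ or in a cap that is not full. Each edge belongs to at most two caps. By \eqref{e:vol} and Lemma \ref{l:cap}(b),
\[
|A|\le C\sum_j\ell_{n_j}^D+C|\partial A|^2 .
\]
It is therefore enough to prove that $\sum_j\ell_{n_j}\le C|\partial A|$.

By maximality, the two caps along the outside of $X_j$ are not full. From any face of the pattern, one can reach the outer face by crossing only inner edges. Hence $X_j$ contains an $n_j$-cell $Y_j$ with one side $\sigma_j$ on the rim of a full cap, and the other side $\sigma'_j$ on the rim of a cap that is not full. Let
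\[
W_j=(\sigma_j\setminus A)\cup(\sigma'_j\cap A)\cup\{\text{endpoints of the edges of $Y_j$ in $\partial A$}\}.
\]
Every path in $Y_j$ from $\sigma_j$ to $\sigma'_j$ meets $W_j$. By duality, $W_j$ contains a path between the terminals of $Y_j$, so $|W_j|\ge\ell_{n_j}$. This bound is clear also when $Y_j$ is an edge.

The cells $Y_j$ share no edges, so each vertex belongs to a bounded number of them. Apply the rim estimate of Lemma \ref{l:cap}(b) to $A$ in the caps that are not full, and to its complement in the full caps. This gives $\sum_j|W_j|\le C|\partial A|$.
\end{proof}

\begin{prop}\label{p:noperc}
Let $q\in(0,1)$, and let $\rho$ be the $\bP_q$-probability that a black path joins the first and last columns of $\Lambda$. If $b\ge(2/\rho)\log(6L^2)$, then the triangulation of Example \ref{x:dim} satisfies $p_c(G)\ge1-q$.
\end{prop}

\begin{proof}
Let $x_n$ be the $\bP_q$-probability that $G_n$ is not crossed, so that $x_0=0$. Suppose that $x_n\le1/(6L^2)$. Then, with probability at least $1/2$, all copies of $G_n$ in a given rhombus are crossed. This event is independent of the colors of the vertices of the rhombus. Hence
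\[
x_{n+1}\le(1-\rho/2)^b\le1/(6L^2),
\]
and the bound holds for every $n$.

Let $A_n$ be the event that, in $G_{n+1}$, all boundary vertices of $\Lambda_*$ are black and all copies of $G_n$ on its boundary edges are crossed. Then $\bP_q(A_n)\ge q^{4L}/2$. On $A_n$, a black cycle surrounds $G_n$. The event $A_n$ depends only on the vertices of $G_{n+1}\setminus G_n$, so almost surely infinitely many $A_n$ occur. All white clusters are then finite.
\end{proof}

\begin{proof}[Proof of (a) $\Rightarrow$ (b) in Theorem \ref{t:dim}]
Let $d<2$. By duality and symmetry, $\rho=1/2$ when $q=1/2$. So for each $L$ there is $q<1/2$ with $\rho\ge1/4$. Take $b=\lceil8\log(6L^2)\rceil$. Proposition \ref{p:noperc} gives $p_c(G)>1/2$. The exponent $D$ tends to $2$ as $L\to\infty$, so Proposition \ref{p:iso} gives $\Dim(G)>d$ for large $L$.
\end{proof}

Taking instead $L=4$, $q$ small and $b$ large proves Remark \ref{r:intro}(ii).

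\subsection{Polynomial growth}

In Example \ref{x:dim}, balls around the terminals of a large cell grow exponentially at first. To obtain polynomial growth we slow down the branching near each terminal. The delays must themselves be easy to cross, so we build them from earlier stages of the same construction.

\begin{example}\label{x:growth}
Given $q\in(0,1)$, fix an integer $b\ge16/q^3$. We define plane graphs $Y(n,i,j)$, for $n,i,j\ge0$, with two terminals and labelled edges. The graph $Y(0,i,j)$ is a single edge labelled $0$. For $n\ge1$, the graph $Y(n,i,j)$ consists of $b$ parallel copies of the following four graphs in series:
\[
\text{an edge labelled }i,\quad Y(n-1,i+1,0),\quad Y(n-1,0,j+1),\quad\text{an edge labelled }j .
\]
Let $Y_n=Y(n,0,0)$. For $n\ge1$ its labels are less than $n$. Let $Y_\infty$ be the rooted $b$-ary tree, with the label $i$ on the edges between generations $i$ and $i+1$. Each terminal of $Y_n$ is the root of a copy of the first $n$ generations of edges of $Y_\infty$, attached to the rest of $Y_n$ only at its leaves.

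Let $X_0$ be a single edge. For $1\le n\le\infty$, obtain $X_n$ from $Y_n$ by replacing each edge labelled $i$ with a copy of $X_{\lfloor i/2\rfloor}$.
\end{example}

The following facts hold by induction. The graph $Y(n,i,j)$ has at most $(4b)^n$ edges and degrees at most $2b$, and its terminals are at distance at least $2^n$. Consequently $X_n$ has at most $(4b)^{2n}$ edges, and its terminals are at distance at least $2^n$. These terminals have degree at most $b$, so all degrees in $X_n$ are at most $2b^2$.

\begin{prop}\label{p:growth}
The graph $X_\infty$ satisfies $p_c(X_\infty)\le q$. Moreover, there is $C$ such that each of its balls of radius $2^k$, $k\ge1$, has at most $C^k$ vertices.
\end{prop}

\begin{proof}
Put in series four graphs that are each crossed with $\bP_q$-probability at least $1/2$, and take $b$ parallel copies. The result is crossed with probability at least $1-(1-q^3/16)^b\ge1/2$. By induction, every $X_n$ with $n<\infty$ is crossed with probability at least $1/2$. If the root of $X_\infty$ is black, its cluster therefore dominates a Galton--Watson tree with mean offspring $bq/2>1$.

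Let $r=2^k$ and $N=2k+5$. Below, $C$ depends only on $b$ and may change. Call an edge of $Y_n$ \emph{long} if its label is at least $N-1$. Its replacement in $X_n$ has terminals at distance at least $4r$. We make two observations, valid for all $n\le\infty$.

\smallskip
(i) \emph{The ball of radius $2r$ about a terminal of $X_n$ has at most $C^k$ vertices.} For $n<N$, this follows from the size of $X_n$. For $n\ge N$, the ball lies in the replacements of the first $N$ generations of edges of the tree at that terminal. There are at most $2b^N$ such edges, and their labels are less than $N$.

\smallskip
(ii) \emph{After the long edges are deleted from $Y_n$, each component has at most $C^k$ vertices.} This is clear if $n\le N$ or $n=\infty$. Otherwise, consider the copies of the graphs $Y(N,i,j)$ inside $Y_n$. A path across such a copy must use an edge labelled $i+N-1$, which is long. Removing the edges and the interior vertices of these copies leaves a forest. Each of its trees consists of one or two $b$-ary trees with a common root, labelled $0,1,2,\dots$ away from the root. After the long edges are deleted, the pieces of this forest have at most $4b^N$ vertices. A component in (ii) thus lies in one copy, or in one piece together with the copies attached to it. Each copy has at most $(4b)^N$ edges, and (ii) follows.

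\smallskip
Now let $B$ be a ball of radius $r$ in $X_\infty$. Among the copies of the graphs $X_n$, $n\le\infty$, that occur in the construction, choose a minimal one containing $B$. Since $B$ is connected, it contains a vertex $v$ of the corresponding $Y_n$. Every vertex of $B$ is joined to $v$ within $B$ by a path of length at most $2r$, which cannot cross the replacement of a long edge. By (ii), these paths stay in the replacements of at most $C^k$ edges of $Y_n$. By (i), they reach at most $C^k$ vertices in each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:growth}]
We may assume $q<1$. Draw $Y_\infty$, and hence $X_\infty$, in the plane without accumulation points. For $1\le n<\infty$ the graph $X_n$ is $2$-connected. So the bounded faces of $X_\infty$ are bounded by simple cycles, and the unbounded faces by bi-infinite simple paths. Cap each bounded face. Fill each unbounded face with the grid $\bZ\times\{0,1,2,\dots\}$, with a diagonal added in each square. The result is a bounded degree triangulation $G$ of the plane, and $p_c(G)\le p_c(X_\infty)\le q$.

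Lemma \ref{l:cap}(a) holds for the half-plane grid as well. Hence the fillings do not change distances in $X_\infty$. By Proposition \ref{p:growth}, a ball $B$ of radius $r$ in $G$ contains at most $Cr^{D'}$ vertices of $X_\infty$, for some constants $C,D'$. Every other vertex of $B$ can be reached in at most $r$ steps within a single filling, starting from one of these vertices or from the center of $B$. Therefore $|B|\le C'r^{D'+2}$.
\end{proof}

\end{document}
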